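\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{\textbf{Heavy-traffic insensitivity of proportionally fair networks with general job sizes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a bandwidth-sharing network under weighted proportional fairness. When job sizes are exponential or phase-type, the numbers of jobs on the routes are known to behave in heavy traffic like a linear image of a reflected Brownian motion. With Poisson arrivals and equal weights, the stationary law of this diffusion has a product form that involves only the mean sizes. It has been conjectured that the same holds for general size distributions.

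We prove this conjecture for all size distributions with finite variance, both for the processes and for their stationary distributions. No density, hazard rate bound, higher moment, or local traffic condition is required. The link prices solve a Skorohod problem driven by the workload of a system that never idles, minus a centered sum of residual sizes. Our main tool is a deterministic state space collapse theorem, from which we deduce that this sum vanishes when space and time are scaled together.
\end{abstract}

\section{Introduction}

Consider a network of links shared by several routes. Jobs arrive on each route, and their sizes are independent and identically distributed (iid). A job uses all links of its route at once and leaves when it has been fully transferred. At every instant, capacity is divided among the routes by weighted proportional fairness \citep{Kelly97}, and the jobs on a route share its allocation equally. This is the flow-level model of data networks introduced by \citet{MR00}.

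Measured file sizes are far from exponential, so one would like performance formulas that do not depend on the size distributions. A single link has this property, since it is a processor sharing queue. Apart from a few special topologies, a proportionally fair network does not \citep{BP03}. The question is whether insensitivity is restored in heavy traffic.

Building on the fluid analysis of \citet{KW04}, \citet{KKLW09} proved a diffusion limit for exponential sizes and for finite mixtures of them. They assumed that each link has a route using that link alone. With equal weights, the stationary law of their limit is described by independent exponential variables, one for each link. \citet{YY12} removed the local traffic condition in a model that serves one job per route at a time, and \citet{STZ14} proved convergence of the stationary distributions for exponential sizes. The conjecture that the product form extends to general sizes was taken up by \citet{VZZ14}, who proved the diffusion limit for phase-type sizes. \citet{WMSY22} proved the steady-state limit for a class of phase-type distributions. These results do not pass to general distributions by approximation, because the convergence is not known to be uniform in the distribution.

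With general sizes, the state must record every residual size. \citet{GW09} obtained a fluid limit, \citet{PTFA12} found a Lyapunov function for the subcritical fluid model, and \citet{FW22} proved that critical fluid solutions approach the invariant manifold from suitable initial states. For a single link, diffusion limits were proved by \citet{Gromoll04} with more than four moments, and by \citet{LSZ13} with Poisson arrivals and finite variance. To our knowledge, neither the diffusion limit nor the steady-state limit has been established for general networks with general sizes.

We prove both. Theorem~\ref{thm:process} gives the diffusion limit for arbitrary weights and for any arrival process that satisfies a functional central limit theorem. Theorem~\ref{thm:steady} gives the limit of the stationary distributions for Poisson arrivals, including the product form. The sizes need only have finite variance, without which the diffusion would have no finite covariance matrix. Deterministic, log-normal, and finite-variance Pareto sizes are all covered.

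One step of our proof parallels the argument of \citet{He13} for overloaded many-server queues. That paper passes to a perturbed system whose servers never idle. It writes the service completion process as a random walk plus centered sums of residual service times. The residuals follow the equilibrium distribution, so these sums vanish under a joint scaling of space and time, and a finite-dimensional diffusion remains. We use a decomposition of the same kind, given in \eqref{eq:decomposition} below. In \citet{He13}, the residuals are in equilibrium by construction. In a network they are coupled through the allocation, and we must prove that they stay close to equilibrium throughout the diffusion time scale.

This is done in Theorem~\ref{thm:collapse}. As in \citet{Bramson98}, we examine the path on windows of fluid length. We use the quadratic functional of \citet{FW22}, which descends from that of \citet{PTFA12}. The functional is difficult to use on the stochastic state, where one arrival has an infinite expected effect on it. We apply it instead to a smooth profile driven by the actual service rates. Large jobs are handled by a separate maximal inequality. For the steady state, we look backward in time, as in \citet{Loynes62}, and run an induction over dyadic scales. This avoids the moment estimates on which tightness proofs usually rest.

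Section~\ref{sec:model} describes the diffusion model and the resulting formulas, and Section~\ref{sec:limits} states the limit theorems. Theorems~\ref{thm:process} and~\ref{thm:steady} are proved in Sections~\ref{sec:process} and~\ref{sec:steady}. Section~\ref{sec:future} lists open questions. The appendix proves Theorem~\ref{thm:collapse}.

\subsection*{Notation}

Vectors are columns, inequalities between them are componentwise, and $|v|$ is the sum of the absolute values of the entries of $v$. Paths are right-continuous with left limits. We write $\Rightarrow$ for convergence in distribution, using the $J_1$ topology for processes. The letter $c$ denotes a finite positive constant that depends only on the fixed network data and may change from line to line.

\section{Diffusion model and performance formulas}\label{sec:model}

There are $I$ routes. Jobs arrive on route $i$ at rate $\lambda_i>0$. Their sizes are copies of a random variable $\xi_i>0$ with distribution function $F_i$, mean $1/\mu_i$, and finite variance. Put $\rho_i=\lambda_i/\mu_i$ and $\bar F_i=1-F_i$. The equilibrium distribution of $F_i$ has density, tail, and mean
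\[
g_i(x)=\mu_i\bar F_i(x),\qquad G_i(x)=\int_x^\infty g_i(v)\dd v,\qquad
\beta_i=\int_0^\infty G_i(x)\dd x=\frac{\mu_i\E[\xi_i^2]}{2}.
\]

An allocation $\Lambda\in\R_+^I$ is feasible if $A\Lambda\le C$ and $A^\circ\Lambda\le C^\circ$. The matrices are nonnegative and the capacities are positive. The $J$ rows of $A$ correspond to the bottleneck links. The rows of $A^\circ$ correspond to the other links, if there are any. We assume throughout that
\begin{equation}
A\text{ has rank }J\text{ and has no zero column.}\label{eq:rank}
\end{equation}
Fix weights $\kappa_i>0$. When route $i$ holds $x_i$ jobs, the network uses the feasible allocation that maximizes $\sum_{i:x_i>0}\kappa_ix_i\log\Lambda_i$ and gives nothing to empty routes. There are Lagrange multipliers $p,p^\circ\ge0$, called \emph{prices}, such that
\begin{equation}
\kappa_ix_i=\Lambda_i(A^\top p+A^{\circ\top}p^\circ)_i,\qquad
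p\cdot(C-A\Lambda)=p^\circ\cdot(C^\circ-A^\circ\Lambda)=0.\label{eq:KKT}
\end{equation}
We fix one choice of prices for each $x$. Summing over $i$ gives
\begin{equation}
\kappa\cdot x=C\cdot p+C^\circ\cdot p^\circ.\label{eq:budget}
\end{equation}

Let $Z_i(t,x)$ be the number of jobs on route $i$ whose residual sizes exceed $x$ at time $t$. The job counts and the bottleneck workloads are
\[
X(t)=Z(t,0)\qquad\text{and}\qquad W(t)=A\int_0^\infty Z(t,x)\dd x .
\]
Let $P(t)$ and $P^\circ(t)$ be the prices at time $t$, and define the \emph{slowdown}
\[
S_i(t)=\kappa_i^{-1}\big(A^\top P(t)+A^{\circ\top}P^\circ(t)\big)_i+1_{\{X_i(t)=0\}} .
\]
Each job on route $i$ is served at rate $1/S_i(t)$. The indicator only keeps $S_i$ positive when the route is empty. By \eqref{eq:rank} and \eqref{eq:budget},
\begin{equation}
|P|\le c|S|\qquad\text{and}\qquad |S|+|P^\circ|\le c(1+|X|).\label{eq:SX}
\end{equation}

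If the prices were frozen at $p=q$ and $p^\circ=0$, each route would be an infinite-server queue. Its mean profile in the steady state would be
\[
z_i^q(x)=(\Delta q)_iG_i(x),\qquad\text{where }\Delta=\diag(\rho_i/\kappa_i)A^\top .
\]
The workload of this profile is $\Gamma q$, where
\[
\Gamma=A\diag(\rho_i\beta_i/\kappa_i)A^\top
\]
is symmetric and positive definite. We therefore approximate the prices by a reflected Brownian motion $\hat Q$ in $\R_+^J$ that satisfies
\begin{equation}
\Gamma\hat Q(t)=\Gamma\hat Q(0)+\hat M(t)+\hat Y(t).\label{eq:RBM}
\end{equation}
Here $\hat M$ is a Brownian motion that starts from $0$ and is independent of $\hat Q(0)$. Each $\hat Y_j$ is nondecreasing, starts from $0$, and increases only when $\hat Q_j=0$. The job counts are approximated by $\Delta\hat Q$.

With Poisson arrivals and $\kappa_i=1$ for all $i$, the model yields the steady-state formula
\begin{equation}
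X_i(\infty)\approx\rho_i\sum_{j=1}^J\frac{A_{ji}U_j}{C_j-(A\rho)_j},\label{eq:formula}
\end{equation}
where $U_1,\ldots,U_J$ are independent exponential variables with mean $1$. The sojourn time of a job of size $x$ on route $i$ is approximately $x$ times the sum in \eqref{eq:formula}. Neither formula involves the size distributions beyond their means.

\section{Limit theorems}\label{sec:limits}

Consider a sequence of networks indexed by $n$. They have the same links, weights, and size distributions. The $n$th network has arrival rates $\lambda_n$ and loads $\rho_n$. From now on, $\lambda>0$ and $\rho$ denote their limits, and $\Delta$, $\Gamma$, and $z^q$ are defined with $\rho$. We assume that
\begin{equation}
A\rho=C,\qquad A^\circ\rho<C^\circ,\qquad \theta_n:=n(C-A\rho_n)\to\theta\in\R^J.\label{eq:HT}
\end{equation}
In each network, the initial state, the arrival process, and the size sequences of the routes are mutually independent. A tilde denotes diffusion scaling, as in $\tilde X_n(t)=X_n(n^2t)/n$ and $\tilde Z_n(t,x)=Z_n(n^2t,x)/n$. Sizes are not scaled.

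Let $E_n(t)$ be the vector of arrival counts in $(0,t]$. Assume that
\begin{equation}
\{n^{-1}(E_n(n^2t)-\lambda_nn^2t):t\ge0\}\Rightarrow\hat E,\label{eq:arrivals}
\end{equation}
where $\hat E$ is a driftless Brownian motion with covariance matrix $\Sigma_E$. Assume also that there are random vectors $q_n\ge0$, determined by the initial states, such that $q_n\Rightarrow\hat Q(0)$ and
\begin{equation}
\sup_{x\ge0}|\tilde Z_n(0,x)-z^{q_n}(x)|+\int_0^\infty|\tilde Z_n(0,x)-z^{q_n}(x)|\dd x\Rightarrow0.\label{eq:initial}
\end{equation}
An empty initial state is allowed. We measure the distance of a state from equilibrium by
\[
\epsilon(t)=\sup_{x\ge0}|Z(t,x)-z^{P(t)}(x)|+|P^\circ(t)| .
\]

\begin{theorem}\label{thm:process}
Assume \eqref{eq:rank} and \eqref{eq:HT}--\eqref{eq:initial}. Let $\hat Q$ solve \eqref{eq:RBM}, where $\hat M$ has drift $-\theta$ and covariance matrix
\[
\Sigma=A\Big(\diag(\mu_i^{-1})\,\Sigma_E\,\diag(\mu_i^{-1})+\diag(\lambda_i\operatorname{Var}\xi_i)\Big)A^\top .
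\]
Then $\tilde\epsilon_n\Rightarrow0$ and
\[
(\tilde X_n,\tilde W_n,\tilde P_n)\Rightarrow(\Delta\hat Q,\Gamma\hat Q,\hat Q)\quad\text{as }n\to\infty .
\]
\end{theorem}

The second theorem settles the insensitivity conjecture for sizes with finite variance.

\begin{theorem}\label{thm:steady}
Assume \eqref{eq:rank} and \eqref{eq:HT} with $\theta>0$, and let the arrival processes be independent Poisson processes. For all large $n$, the $n$th network has a unique stationary distribution. Let $X_n(\infty)$ be the stationary job counts, and let $D_{n,i}(x)$ be the sojourn time of a route-$i$ job of size $x$ that finds the network in the steady state. Then
\[
n^{-1}X_n(\infty)\Rightarrow\Delta\hat Q(\infty)\qquad\text{and}\qquad
n^{-1}D_{n,i}(x)\Rightarrow x\kappa_i^{-1}(A^\top\hat Q(\infty))_i,
\]
where $\hat Q(\infty)$ follows the unique stationary distribution of $\hat Q$. If $\kappa_i=1$ for all $i$, then $\hat Q_1(\infty),\ldots,\hat Q_J(\infty)$ are independent exponential variables with rates $\theta_1,\ldots,\theta_J$.
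\end{theorem}

Both theorems rest on a statement about individual sample paths. We call the input \emph{$(m,\eta)$-regular} on an interval if
\[
\big|\#\{\text{route-$i$ jobs arriving in $(s,t]$ with size}>x\}-\lambda_i(t-s)\bar F_i(x)\big|\le\eta m
\]
for all $i$, all $x\ge0$, and all subintervals $(s,t]$ of length at most $m$.

\begin{theorem}\label{thm:collapse}
Assume \eqref{eq:rank}, $A\rho=C$, and $A^\circ\rho<C^\circ$. There is a constant $c_0\ge1$ with the following property. For every $b\ge1$ and $\delta>0$, there is $\eta\in(0,1)$ such that
\[
\max_iS_i(t)\le c_0bm\qquad\text{and}\qquad\epsilon(t)\le\delta m
\]
whenever $m\ge1/\eta$, the input is $(m,\eta)$-regular on $[t_0,t]$, $|W|\le bm$ on $[t_0,t]$, and at least one of the following holds:
\begin{itemize}
\item[(a)] $t\ge t_0+m/\eta$;
\item[(b)] $\sup_x|Z(t_0,x)-z^q(x)|\le\eta m$ for some $q\ge0$.
\end{itemize}
\end{theorem}

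In case (a), nothing is assumed about the state at $t_0$ except a bound on its workload. This is what allows us to treat the steady state, about which little is known in advance.

\section{Proof of Theorem~\ref{thm:process}}\label{sec:process}

We compare the network with two simpler systems in Section~\ref{sec:perturbed}. In Section~\ref{sec:equivalence}, we show that the centered sum of residuals is negligible. The index $n$ is omitted where it plays no role.

\subsection{Two perturbed systems}\label{sec:perturbed}

In the first perturbed system, every bottleneck link works at full capacity at all times. Its workload, which may be negative, is $W(0)+M(t)$, where
\[
M(t)=A\,(\text{vector of work arriving in }(0,t])-Ct .
\]
The true workload is $W(t)=W(0)+M(t)+Y(t)$, where $Y(t)=\int_0^t(C-A\Lambda(X(s)))\dd s$ is the unused capacity. Define the centered sum of residuals
\[
R(t)=W(t)-\Gamma P(t)=A\int_0^\infty\big(Z(t,x)-z^{P(t)}(x)\big)\dd x .
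\]
Then
\begin{equation}
\Gamma P(t)=\Gamma P(0)+M(t)-\big(R(t)-R(0)\big)+Y(t).\label{eq:decomposition}
\end{equation}
By \eqref{eq:KKT}, $Y_j$ increases only when $P_j=0$. Hence $P$ solves a Skorohod problem exactly.

\begin{lemma}\label{lem:map}
For each path $f$ in $\R^J$ with $f(0)\in\Gamma\R_+^J$, there is a unique pair $(q,y)$ such that $\Gamma q=f+y$, $q\ge0$, $y$ is nondecreasing with $y(0)=0$, and $\int q\cdot\mathrm{d}y=0$. The map $\varphi(f)=q$ satisfies
\[
\sup_{s\le t}|\varphi(f_1)(s)-\varphi(f_2)(s)|\le c\sup_{s\le t}|f_1(s)-f_2(s)| .
\]
If $f(t)=\Gamma q_0-\vartheta t$ with $\vartheta>0$, then $\varphi(f)(t)=0$ for $t\ge c|q_0|/\min_j\vartheta_j$.
\end{lemma}

\begin{proof}
In the variable $\Gamma^{1/2}q$, the constraint $q_j\ge0$ has inward normal $\Gamma^{-1/2}e_j$, where $e_j$ is the $j$th unit vector. This is also the direction in which $y_j$ pushes. So the problem is one of normal reflection in a convex polyhedron. Such a problem has a unique solution, and the solution map is Lipschitz in the uniform norm \citep{Tanaka79,DI91}.

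For linear $f$, comparison with the path stopped at time $s$ shows that $q$ is Lipschitz in time. The derivative of $q\cdot\Gamma q$ is then $-2\vartheta\cdot q$ almost everywhere. Hence $(q\cdot\Gamma q)^{1/2}$ decreases at rate at least $\min_j\vartheta_j/c$ until it vanishes.
\end{proof}

To bound $R$, we must control the large jobs. For $K\ge1$, put
\[
H(t,K)=\sum_i\int_K^\infty Z_i(t,x)\dd x\qquad\text{and}\qquad h(K)=\sum_i\E\big[\xi_i^2\,1_{\{\xi_i>K\}}\big].
\]
Then $h(K)\to0$ as $K\to\infty$, and
\begin{equation}
KG_i(K)+\int_K^\infty G_i(x)\dd x\le ch(K).\label{eq:tailG}
\end{equation}
Splitting the integral at $K$, we obtain
\begin{equation}
|R(t)|\le c\int_0^\infty|Z(t,x)-z^{P(t)}(x)|\dd x\le c\big(K\epsilon(t)+H(t,K)+|P(t)|h(K)\big).\label{eq:Rbound}
\end{equation}

The second perturbed system starts empty at time $t_0$ and serves every job at the fixed rate $1/(Bm)$, where $B,m\ge1$. Number the jobs arriving after $t_0$, and let $a_k$ and $\sigma_k$ be their arrival times and sizes. The work above level $K$ in this system is
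\[
H^*(t)=\sum_{k:\,t_0<a_k\le t}\Big(\sigma_k-K-\frac{t-a_k}{Bm}\Big)^+ .
\]
If all slowdowns are at most $Bm$ on $[t_0,t]$, then
\begin{equation}
H(t,K)\le H^*(t)+H\Big(t_0,K+\frac{t-t_0}{Bm}\Big).\label{eq:domination}
\end{equation}

\begin{lemma}\label{lem:tail}
For $\delta>0$ and deterministic times with $t_1-t_0\ge m$,
\[
\Prob\Big[\text{the input is $(m,1)$-regular on }[t_0,t_1],\ \sup_{t_0\le t\le t_1}H^*(t)>(cBh(K)+\delta)m\Big]
\le\frac{c(t_1-t_0)h(K)}{(\delta m)^2}.
\]
\end{lemma}

\begin{proof}
Condition on the arrival times and routes. We may assume that every subinterval of length $m$ contains at most $cm$ arrivals. Grouping the jobs by age, we get
\[
\E[H^*(t)]\le cm\sum_i\sum_{\ell\ge0}\E\big[(\xi_i-K-\ell/B)^+\big]\le cBh(K)m .
\]
Put $\zeta_k=(\sigma_k-K)^+$ and $a_k'=a_k+Bm\zeta_kV_k$, where the $V_k$ are independent uniform variables on $(0,1)$. Then $H^*(t)$ is the conditional expectation, given the sizes, of
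\[
\sum_k\zeta_k\big(1_{\{a_k\le t\}}-1_{\{a_k'\le t\}}\big).
\]
The summands are independent processes. By Jensen's inequality and symmetrization with independent random signs $\chi_k$,
\[
\E\sup_{t\le t_1}\big|H^*(t)-\E H^*(t)\big|^2
\le8\,\E\sup_t\Big|\sum_{k:\,a_k\le t}\chi_k\zeta_k\Big|^2+8\,\E\sup_t\Big|\sum_{k:\,a_k'\le t}\chi_k\zeta_k\Big|^2,
\]
where only jobs with $a_k\le t_1$ are included. Given everything except the signs, each sum is a martingale in $t$. By Doob's inequality, the right side is at most $64\sum_k\E[\zeta_k^2]\le c(t_1-t_0)h(K)$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Asymptotic equivalence}\label{sec:equivalence}

\begin{lemma}\label{lem:regular}
Fix $\eta\in(0,1)$ and $T>0$. Under \eqref{eq:arrivals}, the input of the $n$th network is $(n,\eta)$-regular on $[0,n^2T]$ with probability tending to $1$. For Poisson arrivals, there is $\gamma>0$ such that, for all large $n$ and all $m\ge n$, the input fails to be $(m,\eta)$-regular on a given interval of length $3nm$ with probability at most $e^{-\gamma m}$.
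\end{lemma}

\begin{proof}
Take $m=n$ in the first case. We first show that the arrival counts on all subintervals $(s,t]$ of length at most $m$ are within $\eta m/2$ of $\lambda_i(t-s)$. In the first case, this holds with probability tending to $1$, because $\lambda_n\to\lambda$ and $\hat E$ is continuous. In the second, apply the exponential maximal inequality for a Poisson process on at most $3n$ overlapping intervals of length $2m$.

Given such arrival times, the jobs in any subinterval form one of $O(m^3)$ blocks, each having at most $cm$ consecutive jobs of a route. For each block, the Dvoretzky--Kiefer--Wolfowitz inequality applies. With probability at least $1-2e^{-\eta^2m/c}$, the number of sizes exceeding $x$ is within $\eta m/2$ of its mean for all $x$. Take a union bound over the blocks.
\end{proof}

By \eqref{eq:HT}, \eqref{eq:arrivals}, Donsker's theorem, and a random time change,
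\begin{equation}
(\tilde W_n(0),\tilde M_n)\Rightarrow(\Gamma\hat Q(0),\hat M).\label{eq:free}
\end{equation}

\begin{lemma}\label{lem:negligible}
Under the conditions of Theorem~\ref{thm:process}, $\sup_{t\le T}(\tilde\epsilon_n(t)+|\tilde R_n(t)|)\Rightarrow0$ for every $T\ge1$.
\end{lemma}

\begin{proof}
Fix $b\ge1$, put $B=c_0(b+1)$, and let $\tau_n=T\wedge\inf\{t:|\tilde W_n(t)|>b\}$. We work on the event $|\tilde W_n(0)|\le b$, and $o_P(1)$ denotes a quantity that tends to $0$ in probability on this event.

The jumps of $\tilde W_n$ are those of $\tilde M_n$, and they vanish by \eqref{eq:free}. So $|\tilde W_n|\le b+1$ on $[0,\tau_n]$, except on an event of vanishing probability. By \eqref{eq:initial} and Lemma~\ref{lem:regular}, we may apply case (b) of Theorem~\ref{thm:collapse} with $m=n$ and any $\delta>0$. Thus
\[
\sup_{t\le\tau_n}\tilde\epsilon_n(t)=o_P(1),
\]
and the slowdowns are at most $Bn$ on $[0,n^2\tau_n]$, again except on an event of vanishing probability.

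By \eqref{eq:initial} and \eqref{eq:tailG}, $H_n(0,K)/n\le cbh(K)+o_P(1)$. We now use \eqref{eq:Rbound}, \eqref{eq:domination}, and Lemma~\ref{lem:tail}. For every $K\ge1$ and $\delta>0$, they give
\[
\limsup_{n\to\infty}\Prob\Big[|\tilde W_n(0)|\le b,\ \sup_{t\le\tau_n}|\tilde R_n(t)|>c(Bh(K)+\delta)\Big]\le\frac{cTh(K)}{\delta^2}.
\]
Letting $K\to\infty$ and then $\delta\to0$ shows that $\sup_{t\le\tau_n}|\tilde R_n(t)|=o_P(1)$.

By \eqref{eq:decomposition}, $\tilde P_n=\varphi(\tilde W_n(0)+\tilde M_n-\tilde R_n)$. Since $\varphi(0)=0$, Lemma~\ref{lem:map} gives
\[
\sup_{t\le\tau_n}|\tilde W_n(t)|\le c\sup_{t\le T}|\tilde W_n(0)+\tilde M_n(t)|+o_P(1),
\]
with $c$ independent of $b$. By \eqref{eq:free}, $\limsup_n\Prob[\tau_n<T]\to0$ as $b\to\infty$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:process}]
By \eqref{eq:free} and Lemma~\ref{lem:negligible}, $\tilde W_n(0)+\tilde M_n-\tilde R_n\Rightarrow\Gamma\hat Q(0)+\hat M$. The limit is continuous, so Lemma~\ref{lem:map} and the continuous mapping theorem give $\tilde P_n\Rightarrow\hat Q$. Finally, $\tilde W_n=\Gamma\tilde P_n+\tilde R_n$ and $|\tilde X_n-\Delta\tilde P_n|\le\tilde\epsilon_n$.
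\end{proof}

\section{Proof of Theorem~\ref{thm:steady}}\label{sec:steady}

In this section, arrivals are Poisson and $\theta>0$. We take $n$ large enough that $\theta/2\le\theta_n\le2\theta$ and $A^\circ\rho_n<C^\circ$.

\subsection{The stationary network}

We first check that a stationary version exists, using a Lyapunov function of the type in \citet{PTFA12}.

\begin{lemma}\label{lem:existence}
The $n$th network regenerates whenever it empties, and the mean cycle length is finite. It has a unique stationary distribution.
\end{lemma}

\begin{proof}
In this proof, write $\rho$ for $\rho_n$. Choose $a\in(0,1)$ with $A\rho\le(1-a)C$ and $A^\circ\rho\le(1-a)C^\circ$. Put $w_i=1/(a+(1-a)G_i)$, so that $w_i(0)=1$, $w_i\le1/a$, and $w_i'=(1-a)g_iw_i^2$. Let
\[
\mathcal V(t)=\sum_i\frac{\kappa_i}{\rho_i}\int_0^\infty Z_i(t,x)^2w_i(x)\dd x .
\]
Starting from any finite state, $\mathcal V$ is integrable on bounded time intervals.

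Put $\pi_i=S_i-1_{\{X_i=0\}}$. If $X_i>0$, the drift of the $i$th term of $\mathcal V$ is
\[
\frac{\kappa_i}{\rho_i}\Big(-\frac{X_i^2}{\pi_i}-\frac{1-a}{\pi_i}\int(Z_iw_i)^2g_i\dd x+\rho_i\int(2Z_i+1)w_ig_i\dd x\Big).
\]
We maximize over the value of $Z_iw_i$ and use $X_i^2/(\rho_i\pi_i)\ge2X_i-\rho_i\pi_i$. The drift is then at most
\[
\kappa_i\Big(-2X_i+\frac{2-a}{1-a}\rho_i\pi_i+\frac1a\Big),
\]
and this bound also holds when $X_i=0$. By \eqref{eq:budget}, $\sum_i\kappa_i\rho_i\pi_i\le(1-a)\kappa\cdot X$. So the drift of $\mathcal V$ is at most $-a\kappa\cdot X+|\kappa|/a$.

It follows that, for some $k\ge1$, the long-run expected fraction of time with $|X|>k$ is at most $1/4$. While $|X|\le k$, each job is served at rate at least $1/(ck)$ by \eqref{eq:SX}. Work above level $K$ arrives at mean rate $\sum_i\rho_iG_i(K)$. So the long-run expected fraction of time with $|X|\le k$ and some residual size above $K$ is at most $ck\sum_i\rho_iG_i(K)$. This is at most $1/4$ for large $K$.

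From any of the remaining states, the network is empty $ckK$ time units later if no job arrives meanwhile. Hence, from any initial state, the network is empty for a positive long-run expected fraction of time. Empty periods are exponential, so the elementary renewal theorem shows that the mean cycle length is finite. The same bound shows that the empty state is reached from every state with a probability bounded away from $0$, and thus almost surely. Existence and uniqueness of the stationary distribution follow.
\end{proof}

From now on, each network is stationary on the whole time axis, jointly with its input. The next lemma shows that very large jobs carry little work, both at time $0$ and in the past.

\begin{lemma}\label{lem:huge}
For fixed $B\ge1$ and $\delta>0$, with probability tending to $1$,
\begin{equation}
H_n(-t,n/B)\le\delta\Big(\frac{\max_iS_{n,i}(0)}{B}+\frac tn\Big)\quad\text{for all }t\ge0.\label{eq:huge}
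\end{equation}
\end{lemma}

\begin{proof}
Between arrivals, $H(t,x)$ decreases at the bounded rate
\[
r(t,x)=\sum_i\frac{Z_i(t,x)}{S_i(t)} .
\]
The increment $H(1,x)-H(0,x)$ is integrable and is a difference of two identically distributed finite variables. It therefore has mean $0$, which means that
\[
\E[r(0,x)]=\sum_i\rho_{n,i}G_i(x).
\]
Put $K=n/B$. Integrating over $x>K$ and using \eqref{eq:tailG}, we get
\[
\E\big[H(0,K)/\max_iS_i(0)\big]\le ch(K)\to0 .
\]
By the maximal ergodic inequality and \eqref{eq:tailG},
\[
\Prob\Big[\sup_{t>0}\frac1t\int_{-t}^0r(s,K)\dd s>\frac\delta n\Big]\le\frac n\delta\sum_i\rho_{n,i}G_i(K)\le\frac{cBh(K)}{\delta}\to0 .
\]
The lemma follows because $H(-t,K)\le H(0,K)+\int_{-t}^0r(s,K)\dd s$.
\end{proof}

\subsection{Tightness and the limit of the stationary distributions}

\begin{lemma}\label{lem:tight}
The sequence $q_n=\tilde P_n(0)$ is tight and satisfies \eqref{eq:initial}.
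\end{lemma}

\begin{proof}
Put $b=2+6|\theta|$ and $B=c_0b$. We will choose $\delta\in(0,1)$ below, depending only on the network data. Given $\delta$, choose $K$ so that the term $cBh(K)$ in Lemma~\ref{lem:tail} and $Bh(K)$ are both at most $\delta$. Then take $\eta$ from Theorem~\ref{thm:collapse} for the pair $(b,\delta/K)$, and let $n\ge1/\eta$.

For $\ell\ge1$, consider the scales $\mathcal M=\{2^k\ell n:k\ge0\}$. Let $\Omega_n$ be the event that \eqref{eq:huge} holds and that, for every $m\in\mathcal M$:
\begin{itemize}
\item[(i)] the input is $(m,\eta)$-regular on $[-3nm,0]$;
\item[(ii)] $|M(t)-M(s)+\theta_n(t-s)/n|\le\delta m$ for $-3nm\le s\le t\le0$;
\item[(iii)] $H^*\le2\delta m$ on $[-2nm,0]$, where $H^*$ is defined with this $m$ and $t_0=-2nm$.
\end{itemize}
By Doob's inequality and Lemma~\ref{lem:tail}, the probability that (i) holds at scale $m$ while (ii) or (iii) fails is at most $cn/(\delta^2m)$. Summing over $\mathcal M$ and using Lemmas~\ref{lem:regular} and~\ref{lem:huge}, we obtain
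\begin{equation}
\liminf_{n\to\infty}\Prob[\Omega_n]\ge1-\frac{c}{\delta^2\ell}.\label{eq:Omega}
\end{equation}

Work on $\Omega_n$. Let $m_*$ be the smallest $m\in\mathcal M$ with $m\ge|W(0)|$, and consider any $m\in\mathcal M$ with $m\ge m_*$. Since $Y$ is nondecreasing, $0\le W(t)\le W(0)-(M(0)-M(t))$ for $t\le0$. Hence, by (ii),
\begin{equation}
|W|\le bm\quad\text{on }[-3nm,0].\label{eq:Wback}
\end{equation}
Case (a) of Theorem~\ref{thm:collapse} now gives
\begin{equation}
\max_iS_i\le Bm\quad\text{and}\quad\epsilon\le\delta m/K\quad\text{on }[-2nm,0].\label{eq:Sback}
\end{equation}
For $t\in[-nm,0]$, it follows from \eqref{eq:domination}, (iii), and \eqref{eq:huge} that
\[
H(t,K)\le H^*(t)+H(-2nm,n/B)\le5\delta m .
\]
By \eqref{eq:Rbound}, there is a constant $c_1$, independent of $\delta$, such that
\begin{equation}
|R|\le c_1\delta m\quad\text{on }[-nm,0].\label{eq:Rback}
\end{equation}

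Restart \eqref{eq:decomposition} at time $-nm$. By (ii) and \eqref{eq:Rback}, the path that drives $P$ on $[-nm,0]$ stays within $(1+2c_1)\delta m$ of the linear path that starts from $\Gamma P(-nm)$ and has slope $-\theta_n/n$. By Lemma~\ref{lem:map}, there are constants $a>0$ and $c_2$, independent of $\delta$, such that
\begin{equation}
|P(-nm)|\le am\quad\text{implies}\quad|P|\le c_2\delta m\text{ on }[-nm/2,0].\label{eq:step}
\end{equation}
Choose $\delta$ so that $c_2\delta\le a/2$ and $(\|\Gamma\|c_2+c_1)\delta\le1/2$, where $\|\Gamma\|$ is the operator norm. If the hypothesis of \eqref{eq:step} holds at scale $m$, it then holds at scale $m/2$.

For fixed $n$, stationarity implies that $P(-nm)/m\to0$ in probability as $m\to\infty$. So the hypothesis holds almost surely for infinitely many $m\in\mathcal M$. Descending through the scales, we find that it holds for $m_*$. Consequently,
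\[
|W(0)|\le|\Gamma P(0)|+|R(0)|\le m_*/2 .
\]
By the minimality of $m_*$, this forces $m_*=\ell n$. Tightness of $q_n$ now follows from \eqref{eq:SX}, \eqref{eq:Omega}, and \eqref{eq:Sback}.

It remains to verify \eqref{eq:initial}. Fix $\ell$ and take $m=\ell n$, so that \eqref{eq:Wback} and \eqref{eq:Sback} hold on $\Omega_n$. Lemma~\ref{lem:regular} gives regularity with any tolerance, so Theorem~\ref{thm:collapse} shows that $1_{\Omega_n}\tilde\epsilon_n(0)\Rightarrow0$. For any $K'\ge1$ and $\delta'>0$, \eqref{eq:domination} and Lemmas~\ref{lem:tail} and~\ref{lem:huge} give
\[
\limsup_{n\to\infty}\Prob\big[\Omega_n,\ H_n(0,K')>(cBh(K')+4\delta')m\big]\le\frac{ch(K')}{\delta'^2\ell}.
\]
Insert these bounds into \eqref{eq:Rbound}. Letting $K'\to\infty$, then $\delta'\to0$, and finally $\ell\to\infty$ proves \eqref{eq:initial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steady}]
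By Lemma~\ref{lem:tight}, every subsequence has a further subsequence to which Theorem~\ref{thm:process} applies. Along it, $\tilde P_n\Rightarrow\hat Q$. Each $\tilde P_n$ is stationary, so the law of $\hat Q(0)$ is stationary for $\hat Q$.

For Poisson arrivals, $\Sigma=2A\diag(\rho_i\beta_i)A^\top$ is positive definite. Thus $\hat Q$ is a nondegenerate semimartingale reflected Brownian motion in the orthant, with reflection matrix $\Gamma^{-1}$. Such a process has a unique stationary distribution if all solutions of its Skorohod problem without noise converge to the origin \citep{DW94}. Lemma~\ref{lem:map} verifies this condition. Hence $\tilde P_n(0)\Rightarrow\hat Q(\infty)$ and $\tilde X_n(0)\Rightarrow\Delta\hat Q(\infty)$ along the whole sequence.

Adding one job of size $x$ at time $0$ does not affect \eqref{eq:initial}. By Theorem~\ref{thm:process}, $\tilde S_{n,i}\Rightarrow\kappa_i^{-1}(A^\top\hat Q)_i$ in the network with this job added. The sojourn time $D=D_{n,i}(x)$ satisfies $\int_0^D\mathrm{d}t/S_{n,i}(t)=x$. So $D/x$ lies between the infimum and the supremum of $S_{n,i}$ on $[0,D]$. It follows that $D/n^2\Rightarrow0$, and the continuity of $\hat Q$ gives the stated limit.

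Finally, let $\kappa_i=1$ for all $i$. Then $\Sigma=2\Gamma$. The process $\Gamma^{1/2}\hat Q$ is a normally reflected Brownian motion in a convex cone, with drift $\nu=-\Gamma^{-1/2}\theta$ and twice the identity as its covariance matrix. Such a process has invariant density proportional to $v\mapsto\exp(\nu\cdot v)$ \citep{HW87,Williams87}. As in \citet{KKLW09}, substituting $v=\Gamma^{1/2}q$ turns this into $\exp(-\theta\cdot q)$ on $\R_+^J$, which is the product form.
\end{proof}

\section{Future work}\label{sec:future}

The limit in \eqref{eq:formula} makes sense whenever the sizes have finite means, and for a single link it is valid in that generality. Our proof needs finite variance, both for the Brownian limit and for Lemmas~\ref{lem:tail} and~\ref{lem:huge}. We do not know whether the product form survives in a network when the variance is infinite.

Theorem~\ref{thm:steady} concerns distributions. We have not proved convergence of the means, which would require uniform integrability. We have also not treated $\alpha$-fair allocations with $\alpha\ne1$. For those, the invariant workloads form a curved cone, and Lemma~\ref{lem:map} no longer applies.

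\appendix
\section*{Appendix: Proof of Theorem~\ref{thm:collapse}}
\setcounter{section}{1}
\setcounter{equation}{0}

We first show that a bound on the workload implies a bound on the slowdowns.

\begin{lemma}\label{lem:count}
Suppose that $m\ge1$, $\eta\le1\wedge\min_i\lambda_i/4$, the input is $(m,\eta)$-regular on $[t_0,t]$, and $|W|\le bm$ on this interval. There is an integer $\ell\le cb$ such that $|X(s)|\le cbm$ for $s\in[t_0+\ell m,t]$. In case (b), this bound holds on all of $[t_0,t]$, and $|q|\le cbm$.
\end{lemma}

\begin{proof}
Choose $a>0$ with $\bar F_i(2a)\ge1/2$ for all $i$, and let $\Lambda^*$ bound all feasible allocations. In $(s-\ell m,s]$, at most $2\lambda_i\ell m$ jobs arrive on route $i$. At least $\lambda_i\ell m/4$ of them have size greater than $2a$.

Suppose that $X_i(s)>(2\lambda_i+\Lambda^*/a)\ell m$. Then $X_i>\Lambda^*\ell m/a$ throughout this interval, so no job on route $i$ receives more than $a$ units of service during it. The route therefore holds at least $a\lambda_i\ell m/4$ units of work at time $s$. Since $A$ has no zero column, this contradicts $|W(s)|\le bm$ when $\ell$ is a suitable multiple of $b$.

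In case (b), integrating over $x\in[0,1]$ gives $|\Delta q|\le c(|W(t_0)|+m)$. So $|q|$ and $|X(t_0)|$ are at most $cbm$. At most $c\ell m$ jobs arrive in the next $\ell m$ time units.
\end{proof}

By \eqref{eq:SX}, the lemma gives the first assertion of the theorem. To prove the second, fix $b$ and take any sequence of paths that satisfy the hypotheses with $\eta\to0$. It suffices to show that $\epsilon(t)/m\to0$ along a subsequence. We may assume that the same case, (a) or (b), holds along the whole sequence. In case (a), we replace $t_0$ by $t_0+\ell m$. Below, $o(1)$ refers to this sequence, and constants may depend on $b$.

Shift the time $t$ to $0$, and measure time in units of $m$. Divide counts, workloads, prices, slowdowns, and the vector $q$ of case (b) by $m$, keeping the same symbols. A job on route $i$ is still served at rate $1/S_i$. We have $0<S_i\le B:=c_0b$ on $[t_0,0]$.

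We extend the path to times before $t_0$. In case (a), $t_0\to-\infty$, and we simply put $S_i=B$ there. In case (b), we put
\[
Z(s,\cdot)=z^q,\qquad P(s)=q,\qquad P^\circ(s)=0,\qquad S_i(s)=\kappa_i^{-1}(A^\top q)_i+m^{-1}
\]
for $s<t_0$, enlarging $c_0$ if needed. In both cases, for each fixed $L$, \eqref{eq:budget} and $A\rho=C$ give
\begin{equation}
\sum_i\kappa_i\rho_iS_i(s)=\kappa\cdot X(s)-P^\circ(s)\cdot(C^\circ-A^\circ\rho)+o(1)\label{eq:balance}
\end{equation}
uniformly on $[-L,0]$.

Let $\psi_i(r,s)=\int_r^s\mathrm{d}v/S_i(v)$. This is the service received during $(r,s]$ by a job that stays on route $i$ throughout. Define the smooth profile
\begin{equation}
f_i(s,x)=\lambda_i\int_{-\infty}^s\bar F_i\big(x+\psi_i(r,s)\big)\dd r .\label{eq:profile}
\end{equation}
Changing the variable of integration to $\psi_i(r,s)$ and using $S_i\le B$, we find that
\begin{equation}
0\le f_i(s,x)\le\rho_iBG_i(x)\qquad\text{and}\qquad0\le-\partial_xf_i(s,x)\le\rho_iBg_i(x).\label{eq:profilebounds}
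\end{equation}
Since $S_i$ is positive and piecewise constant, $f_i$ is locally Lipschitz in $(s,x)$, and
\begin{equation}
\partial_sf_i=S_i^{-1}\partial_xf_i+\rho_ig_i\quad\text{almost everywhere.}\label{eq:transport}
\end{equation}

\begin{lemma}\label{lem:profile}
For each fixed $L$,
\[
\sup_{-L\le s\le0}\ \sup_{x\ge0}|Z(s,x)-f(s,x)|=o(1).
\]
Moreover, uniformly for $s\in[-L,0]$,
\begin{equation}
A\int_0^\infty f(0,x)\dd x\ge A\int_0^\infty f(s,x)\dd x-o(1).\label{eq:monotone}
\end{equation}
\end{lemma}

\begin{proof}
For $s<t_0$ in case (b), $f_i(s,x)=\rho_iS_i(s)G_i(x)$, and the first claim is immediate. Let $s\ge t_0$, fix $T\ge1$, and put $s_0=t_0\vee(s-T)$.

A job arriving at $r\in(s_0,s]$ is counted in $Z_i(s,x)$ exactly when its size exceeds $x+\psi_i(r,s)$. This threshold is monotone in $r$. Split $(s_0,s]$ into cells of length at most $\sqrt\eta$, and bound the threshold on each cell by its values at the endpoints. Regularity gives an error of at most $\eta$ per cell, and the gaps between the upper and lower bounds telescope. So these jobs contribute the part of \eqref{eq:profile} over $(s_0,s]$, with an error of at most $cT\sqrt\eta$.

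The earlier jobs contribute $Z_i(s_0,x+\psi_i(s_0,s))$, and the rest of the integral equals $f_i(s_0,x+\psi_i(s_0,s))$. If $s_0=s-T$, then $\psi_i(s_0,s)\ge T/B$. The first quantity is then at most $cbB/T$ by the workload bound, and the second is at most $\rho_iBG_i(T/B)$. If $s_0>s-T$ and $\eta$ is small, we are in case (b) with $s_0=t_0$, and the two quantities differ by $o(1)$. Letting $T\to\infty$ proves the first claim.

For \eqref{eq:monotone}, we may assume that $s\ge t_0$, since $f$ is constant in time before $t_0$ in case (b). Fix $K$. The truncated workload $A\int_0^KZ\dd x$ decreases at rate at most $C$. By regularity, arrivals in $(s,0]$ add $|s|A\rho^K+o(1)$ to it, where $\rho_i^K=\rho_i(1-G_i(K))$. Since $A\rho=C$, its net change is at least $-LA(\rho-\rho^K)-o(1)$. Replace $Z$ by $f$ using the first claim, and let $K\to\infty$ using \eqref{eq:profilebounds}.
\end{proof}

\begin{lemma}\label{lem:energy}
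There are bounded vectors $q_*\ge0$, one for each path, such that
\[
\sup_{x\ge0}|Z(0,x)-z^{q_*}(x)|=o(1).
\]
\end{lemma}

\begin{proof}
Put $y_i=f_i/(\rho_iG_i)\in[0,B]$ on the interval $\{x:G_i(x)>0\}$. All integrals below are over this interval. Define
\[
\mathcal E(s)=\sum_i\kappa_i\rho_i\int y_i(s,x)^2G_i(x)\dd x\le B^2\sum_i\kappa_i\rho_i\beta_i .
\]
We differentiate using \eqref{eq:transport} and integrate by parts in $x$. This is justified by \eqref{eq:profilebounds}, which also shows that the boundary term $f_i^2/G_i$ vanishes at the right endpoint. Since $\int g_i\dd x=1$, for almost every $s$,
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\int y_i^2G_i\dd x
&=-\frac1{S_i}\Big(y_i(s,0)^2+\int y_i^2g_i\dd x\Big)+2\int y_ig_i\dd x\\
&=\frac1{S_i}\Big(S_i^2-y_i(s,0)^2-\int(y_i-S_i)^2g_i\dd x\Big)\\
&\le2\big(S_i-y_i(s,0)\big)-\frac1B\int(y_i-S_i)^2g_i\dd x .
\end{align*}
Fix $L\ge1$. By Lemma~\ref{lem:profile}, $\rho_iy_i(s,0)=X_i(s)+o(1)$ on $[-L,0]$. Summing over $i$ and using \eqref{eq:balance}, we obtain
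\begin{equation}
\mathcal E'(s)\le-\mathcal D(s)+o(1)\quad\text{on }[-L,0],\label{eq:dissipation}
\end{equation}
where
\[
\mathcal D(s)=\frac1B\sum_i\kappa_i\rho_i\int(y_i-S_i)^2g_i\dd x+2P^\circ(s)\cdot(C^\circ-A^\circ\rho)\ge0 .
\]
Because $\mathcal E$ is bounded, there is $s_*\in[-L,0]$ with $\mathcal D(s_*)\le c/L+o(1)$. Put $q_*=P(s_*)$, which is bounded by \eqref{eq:SX}, and define
\begin{align*}
\mathcal E_*(s)&=\sum_i\kappa_i\rho_i\int\big(y_i(s,x)-\kappa_i^{-1}(A^\top q_*)_i\big)^2G_i(x)\dd x\\
&=\mathcal E(s)-2q_*\cdot A\int f(s,x)\dd x+q_*\cdot\Gamma q_* .
\end{align*}
Since $q_*\ge0$, \eqref{eq:monotone} and \eqref{eq:dissipation} imply that
\begin{equation}
\mathcal E_*(0)\le\mathcal E_*(s_*)+o(1).\label{eq:fejer}
\end{equation}

The bound on $\mathcal D(s_*)$ gives $|P^\circ(s_*)|\le c/L+o(1)$, so $S_i(s_*)$ is within $c/L+o(1)$ of $\kappa_i^{-1}(A^\top q_*)_i$. Splitting each integral according to whether $G_i\le\sqrt L\,g_i$, we get
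\[
\mathcal E_*(s_*)\le\omega(L)+o(1),\qquad
\omega(L)=\frac c{\sqrt L}+c\sum_i\int G_i\,1_{\{G_i>\sqrt Lg_i\}}\dd x .
\]
We have $g_i(x)>0$ whenever $G_i(x)>0$, and $G_i$ is integrable. Hence $\omega(L)\to0$ as $L\to\infty$.

Since $G_i\le1$,
\[
\sum_i\int_0^\infty\big(f_i(0,x)-z_i^{q_*}(x)\big)^2\dd x\le c\,\mathcal E_*(0).
\]
Both profiles are Lipschitz in $x$, with bounded constants. Their uniform distance is therefore at most $c\,\mathcal E_*(0)^{1/3}$. By \eqref{eq:fejer} and Lemma~\ref{lem:profile},
\[
\sup_x|Z(0,x)-z^{q_*}(x)|\le c\,\omega(L)^{1/3}+o(1).
\]
Letting $L\to\infty$ slowly along the sequence proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
It remains to identify $q_*$ with the prices at time $0$. Pass to a subsequence along which $q_*$, $P(0)$, $P^\circ(0)$, and the allocation at time $0$ converge, to $\bar q$, $p$, $p^\circ$, and $\Lambda$, respectively. Put
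\[
u=A^\top\bar q\qquad\text{and}\qquad v=A^\top p+A^{\circ\top}p^\circ .
\]
By Lemma~\ref{lem:energy}, $\kappa_iX_i(0)\to\rho_iu_i$. Then \eqref{eq:KKT}, \eqref{eq:budget}, and feasibility give, in that order,
\[
\Lambda_iv_i=\rho_iu_i,\qquad
\rho\cdot v=\rho\cdot u-p^\circ\cdot(C^\circ-A^\circ\rho),\qquad
\Lambda\cdot u\le C\cdot\bar q=\rho\cdot u .
\]
By the first identity, $\rho_iu_i$ is the geometric mean of $\rho_iv_i$ and $\Lambda_iu_i$. Comparing it with their arithmetic mean and summing over $i$, we get
\[
2\rho\cdot u\le\rho\cdot v+\Lambda\cdot u\le2\rho\cdot u-p^\circ\cdot(C^\circ-A^\circ\rho).
\]
So $p^\circ=0$, and the two means are equal for every $i$. This gives $\rho_iv_i=\rho_iu_i$, that is, $A^\top p=A^\top\bar q$. By \eqref{eq:rank}, $p=\bar q$. Lemma~\ref{lem:energy} now shows that the scaled distance $\epsilon(0)$ tends to $0$, as required.
\end{proof}

\end{document}
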